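\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Laguerre histories and the Heisenberg chain]{Laguerre histories and the Heisenberg ferromagnetic chain at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interchange process on a segment with a weight $\lambda\ge1$ per cycle. Reading the permutation from left to right, as in the combinatorial theory of J-fractions, we show that its long cycles are governed by a continuous-time Laguerre history, and we express the limit law of the cycle length by a continued fraction. The case $\lambda=2$ confirms predictions of Takahashi and his coauthors for the spin-$\frac12$ Heisenberg ferromagnetic chain. As the temperature $T$ tends to zero, the spin correlations on the scale $1/T$ converge to those of Brownian motion on the sphere, and the susceptibility is asymptotic to $J/(24T^2)$.
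\end{abstract}

\keywords{Permutation, cycle, Laguerre history, continued fraction, interchange process, Heisenberg ferromagnet}
\maketitle

\section{Introduction}

An identity of T\'oth \cite{To93} turns the quantum Heisenberg ferromagnet into a count of permutations by cycles. We recall it for the chain $[n]=\{1,\dots,n\}$. Let $\mathbf S_x=(S^1_x,S^2_x,S^3_x)$ be the spin-$\frac12$ operators on $(\mathbb C^2)^{\otimes n}$, fix $J>0$, and put
\[
\mathcal H=-J\sum_{x=1}^{n-1}\mathbf S_x\cdot\mathbf S_{x+1},\qquad
\langle A\rangle=\frac{\tr Ae^{-\mathcal H/T}}{\tr e^{-\mathcal H/T}},\qquad
\chi_n=\frac1{nT}\sum_{x,y\in[n]}\langle S^3_xS^3_y\rangle .
\]
The \emph{interchange process} starts from the identity of $\Sym_n$ and performs each adjacent transposition at rate $1$. Let $p_\beta$ be its law at time $\beta$. For $\lambda\ge1$ define the probability measure
\begin{equation}\label{eq:model}
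\PP(\sigma)=Z^{-1}\lambda^{\cyc\sigma}p_\beta(\sigma),
\end{equation}
where $\cyc\sigma$ is the number of cycles. Write $x\sim y$ if $x$ and $y$ lie in the same cycle. For $\lambda=2$ and $\beta=J/(2T)$, T\'oth's identity is
\begin{equation}\label{eq:toth}
\langle\mathbf S_x\cdot\mathbf S_y\rangle=3\langle S^3_xS^3_y\rangle=\tfrac34\,\PP(x\sim y).
\end{equation}

The chain orders only at $T=0$. Numerical solutions of the Bethe ansatz equations \cite{TY85} and modified spin-wave theory \cite{Ta86} led to the following description of this critical point.

\begin{conjecture}[Takahashi, Yamada]\label{conj1}
In the infinite chain, as $T\to0$, the susceptibility is asymptotic to $J/(24T^2)$, and $\langle\mathbf S_x\cdot\mathbf S_y\rangle=\frac14e^{-4T|x-y|/J}+o(1)$ when $|x-y|$ is of order $1/T$.
\end{conjecture}

It was later argued in \cite{NT94,TNS96} that on this scale the chain behaves like a classical continuous chain of unit vectors. For correlation functions the prediction reads as follows.

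\begin{conjecture}[Nakamura, Sachdev, Takahashi]\label{conj2}
As $T\to0$, with lengths measured in units of $J/(2T)$, the correlations of $2\mathbf S_x$ at distinct sites converge to those of stationary Brownian motion on the unit sphere.
\end{conjecture}

On the rigorous side, Napi\'orkowski and Seiringer \cite{NS21} established the spin-wave asymptotics of the free energy, and the method of McBryan--Spencer and Koma--Tasaki \cite{MS77,KT92} bounds the correlation length from above by $O(1/T)$. We know of no earlier proof of a lower bound of that order. For $\lambda=1$, Kozma and Sidoravicius announced that the cycle through a given point has expected length of order $\min(\beta+1,n)$, see \cite[Section 1.2.4]{GP18}. Gladkich and Peled \cite{GP18} and Zhong \cite{Zh23} proved analogous estimates, and Poisson--Dirichlet limits, for two Mallows models by exposing the permutation along the diagonal. Their proofs rest on sampling algorithms, and their models carry no cycle weight.

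We approach the two conjectures through the encoding of permutations by labelled paths, or \emph{Laguerre histories}. Han, Mao and Zeng \cite{HMZ21}, building on Flajolet \cite{Fl80} and on Sokal and Zeng \cite{SZ20}, used this encoding to identify distributions of cycle statistics from the coefficients of a J-fraction. A special case of their formulas is
\begin{equation}\label{eq:J}
\sum_{n\ge0}z^n\sum_{\sigma\in\Sym_n}\lambda^{\cyc\sigma}
=\cfrac1{1-\lambda z-\cfrac{\lambda z^2}{1-(\lambda+2)z-\cfrac{2(\lambda+1)z^2}{\cdots}}},
\end{equation}
with $m$th numerator $m(\lambda+m-1)z^2$. This coefficient has a simple meaning. The arcs $i\to\sigma(i)$ with both ends in $[t]$ form cycles and, say, $m$ paths. If $t+1$ is a cycle peak, it joins the end of a path to the beginning of a path. There are $m^2$ choices, and the $m$ choices that close a cycle have weight $\lambda$.

We have no such fraction for the measure \eqref{eq:model}. We show, however, that the same rule holds in the limit for the paths through finitely many marked points.

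\subsection{Main results}
Fix \emph{tags} $s_1<\dots<s_k$ in $[n]$. If $s_b$ is the first tag among $\sigma(s_a),\sigma^2(s_a),\dots$, then
\begin{itemize}
\item the piece of orbit from $s_a$ to $s_b$ is the \emph{link} $a\to b$;
\item its \emph{height} is its largest vertex, endpoints included.
\end{itemize}
Let $\Sigma_t$ be the digraph on $\{a:s_a\le t\}$ formed by the links of height at most $t$. It consists of paths and cycles, and $\Sigma_n$ is the permutation induced by $\sigma$ on the tags. For example, let $\sigma=(1\,4\,3\,7\,5)(2\,6)$ with tags $1,2,3$. The links $1\to3$, $2\to2$, $3\to1$ have heights $4,6,7$, and $\Sigma_7=(1\,3)(2)$.

Given reals $x_1\le\dots\le x_k$, define the \emph{continuous Laguerre history} $\Sigma^*(x)$ as the following Markov chain, started from the empty digraph.
\begin{itemize}
\item At time $x_a$ the vertex $a$ appears as a one-point path.
\item If $a$ ends a path and $b$ begins a path, the arc $a\to b$ is added at rate $\lambda$ if it closes a cycle, and at rate $1$ otherwise.
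\end{itemize}
With $m$ paths present the total rate is $m(\lambda+m-1)$, as in \eqref{eq:J}. The chain ends in a permutation $\Sigma^*(\infty)\in\Sym_k$. If the order along the paths is forgotten, it is Kingman's coalescent with killing.

Throughout the paper $\lambda\ge1$ and $k$ are fixed, $\beta\to\infty$, and $n$ and the tags depend on $\beta$.

\begin{theorem}\label{thm:main}
Suppose that
\begin{equation}\label{eq:hyp}
\min(s_1,n-s_k)/\sqrt\beta\to\infty,\qquad (s_a-s_1)/\beta\to x_a<\infty\quad(1\le a\le k).
\end{equation}
Then $\Sigma_n$ converges in distribution to $\Sigma^*(\infty)$. In particular,
\[
\PP(s_1\sim s_2)\to\frac{e^{-\lambda(x_2-x_1)}}{\lambda+1}.
\]
\end{theorem}

Summing over histories gives the law of the cycle lengths.

\begin{theorem}\label{thm:length}
If $\min(s,n-s)/\beta\to\infty$, then the length of the cycle through $s$, divided by $\beta$, converges in distribution to the random variable $\Lambda$ determined by
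\begin{equation}\label{eq:S}
\sum_{m\ge0}\frac{\EE\Lambda^m}{(m+1)!}z^m=\cfrac1{1-\cfrac{\alpha_1z}{1-\cfrac{\alpha_2z}{1-\cdots}}},
\qquad \alpha_j=\frac1{(\lambda+j-1)(\lambda+j)}.
\end{equation}
If instead $n/\sqrt\beta\to\infty$ and $n/\beta\to0$, then the ranked cycle lengths, divided by $n$, converge to the Poisson--Dirichlet law with parameter $\lambda$.
\end{theorem}

Let $\mathbf b=(b^1,b^2,b^3)$ be stationary Brownian motion on the unit sphere, with the Laplacian $\Delta$ as generator. The next theorem confirms Conjectures \ref{conj1} and \ref{conj2}, and gives the finite-size scaling function in a magnetic field.

\begin{theorem}\label{thm:spin}
Let $T\to0$ and $\beta=J/(2T)$.
\begin{enumerate}
\item[(a)] Under \eqref{eq:hyp}, for all $i_1,\dots,i_k\in\{1,2,3\}$,
\[
\langle S^{i_1}_{s_1}\cdots S^{i_k}_{s_k}\rangle\to2^{-k}\,\EE\,b^{i_1}(x_1)\cdots b^{i_k}(x_k).
\]
In particular $\langle\mathbf S_{s_1}\cdot\mathbf S_{s_2}\rangle=\frac14e^{-4T(s_2-s_1)/J}+o(1)$.
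\item[(b)] If $nT\to\infty$, then $T^2\chi_n\to J/24$.
\item[(c)] If $n/\beta\to\tau\in(0,\infty)$ and $h\in\mathbb R$, then $\langle\exp(2h\beta^{-1}\sum_xS^3_x)\rangle\to\Psi(\tau,h)$, where for $z>|h|$
\begin{equation}\label{eq:rotor}
\int_0^\infty e^{-z\tau}\Psi(\tau,h)\,d\tau=\cfrac1{z-\cfrac{h^2/3}{z+2-\cfrac{4h^2/15}{z+6-\cdots}}},
\end{equation}
with denominators $z+j(j+1)$ and numerators $j^2h^2/(4j^2-1)$.
\end{enumerate}
\end{theorem}

\begin{rem}
Parts (a) and (b) put no upper bound on $n$. Hence they also hold when the limit $n\to\infty$ is taken first.
\end{rem}

Theorems \ref{thm:main} and \ref{thm:length} are proved in Section 2, where the central step is Proposition \ref{prop:arc}. Section 3 translates them into Theorem \ref{thm:spin}, and Section 4 lists what remains open.

\subsection{Strands and uncrossing}
We use the following picture of the interchange process. On each bond $\{i,i+1\}$ place a Poisson process of \emph{rings} of rate $2$ in the time interval $[0,\beta]$. Declare each ring active or inactive by a fair coin. The \emph{strand} from $x$ starts at site $x$ at time $0$, jumps across every active ring it meets, and ends at $\sigma(x)$. When times $0$ and $\beta$ are identified, the strands form \emph{loops}, one for each cycle. Let $\PP_1$ be the law of the rings and coins. We also write $\PP$ for this law reweighted by $\lambda^{\cyc\sigma}$. The law of $\sigma$ is invariant under inversion and under reflection of $[n]$.

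Two strands \emph{touch} if they meet a common ring. No third strand meets that ring. If the strands from $x$ and $x'$ touch, flip the coin at their first common ring. This is an involution that preserves $\PP_1$ and changes $\sigma$ into $\sigma\circ(x\,x')$.

If $x<x'$ and $\sigma(x)>\sigma(x')$, the two strands must touch. We then say that $\sigma'=\sigma\circ(x\,x')$ is obtained by \emph{uncrossing}. The involution gives $p_\beta(\sigma')\ge p_\beta(\sigma)$, a case of the monotonicity in Bruhat order proved by Lyons and White \cite{LW23}. Hence
\begin{equation}\label{eq:uncross}
\PP(\sigma')\ge\begin{cases}\lambda\,\PP(\sigma)&\text{if $x\sim x'$ in $\sigma$},\\ \lambda^{-1}\PP(\sigma)&\text{otherwise}.\end{cases}
\end{equation}

\section{Proof of the main results}

Put $W=\sqrt{2\beta}$, and let $\varphi$ be the standard normal density. All estimates are for large $\beta$. The positive constants $c,C$ depend only on $\lambda$ and $k$ unless stated otherwise. An estimate proved for every sequence of data holds uniformly, and we use this without comment.

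\subsection{A law of large numbers}
For intervals $I,I'\subset[n]$ put
\[
N(I,I')=\#\{i\in I:\sigma(i)\in I'\},\qquad \nu(I,I')=\frac1W\sum_{i\in I,\,j\in I'}\varphi\Big(\frac{j-i}W\Big).
\]
We shall see that the cycle weight is too weak to affect these counts.

Let $t\in[n]$, let $L=\lceil KW\rceil$ with $K$ fixed, and let $V=\{i\in[n]:|i-t|<L\}$. A ring is \emph{inner} if its bond has an end in $V$. Let $\EE_V$ denote $\PP_1$-expectation over the inner rings, the others being fixed arbitrarily. Define
\begin{itemize}
\item $\cyc_V$, the number of cycles of $\sigma$ that meet $V$;
\item $X$, the number of strands that start outside $V$ and visit $t$;
\item $N_V$, the number of strands from $I$ to $I'$ that stay in $V$.
\end{itemize}

\begin{lemma}\label{lem:moments}
For a fixed integer $M\ge1$ and for $0<\eta<1$,
\[
\EE_VM^{\cyc_V}\le e^{o(W)},\qquad \EE_VM^X\le e^{2M\beta/L},\qquad \EE_V(1-\eta)^{N_V}\le e^{-\eta\EE_VN_V}.
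\]
\end{lemma}

\begin{proof}
Put $v=\sqrt W$. Delete the active rings that lie on the boundary bonds of $V$ before time $v$. Each deletion changes $\cyc_V$ by at most one, and their number is Poisson with mean at most $2v$. So the deletion costs a factor at most $e^{2Mv}$. Afterwards $\cyc_V=\cyc(\pi\rho)$, where $\rho$ is the interchange process on $V$ at time $v$ and $\pi$ is a permutation of $V$ independent of $\rho$.

Let permutations act on $(\mathbb C^M)^{\otimes V}$, and let $H_V=\sum(1-(i\ i+1))$, summed over the bonds inside $V$. Given $\pi$, the mean of $M^{\cyc(\pi\rho)}$ is $\tr\pi e^{-vH_V}\le\tr e^{-vH_V}$. Every term of $H_V$ is positive semidefinite. Cutting $V$ into blocks of $B$ sites therefore gives
\[
\tr e^{-vH_V}\le M^B\big(\tr e^{-vH_{[B]}}\big)^{|V|/B}.
\]
As $v\to\infty$, the last trace tends to $\frac1{B!}\sum_{\rho\in\Sym_B}M^{\cyc\rho}=\binom{B+M-1}B\le(B+1)^M$. Since $B$ is arbitrary, the first bound follows.

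The other two bounds use Liggett's comparison \cite[Chapter VIII]{Li85}. Let marks move with the strands, and let $g>0$. The drift of $\prod_{i\text{ marked}}g(i)$ is at most what it would be for independent walks. Indeed, the two jumps suppressed between adjacent marks $i,j$ would contribute a positive multiple of $g(i)/g(j)+g(j)/g(i)-2\ge0$.

For the third bound, mark $I\cap V$ at time $0$ and erase marks that leave $V$. Let $g_r(i)$ be $1$ minus $\eta$ times the probability that a walk from $i$ stays in $V$ for time $\beta-r$ and ends in $I'$. The product of $g_r$ over the marks at time $r$ is a supermartingale, and the bound follows.

For the second bound, suppose $t-L\ge1$ and start with no marks in $(t-L,t)$. Mark each strand that enters this interval from $t-L$. Erase the mark when the strand leaves the interval, and let $X^-$ count the marks that arrive at $t$. Let $g$ be affine with $g(t-L)=1$ and $g(t)=M$. In $M^{X^-}\prod_{i\text{ marked}}g(i)$ only the entrance bond can produce a positive drift, and its relative size is at most $g(t-L+1)-1\le M/L$. Thus $\EE_VM^{X^-}\le e^{M\beta/L}$. If $t-L<1$, put $X^-=0$. The analogous count $X^+$ on the right is independent of $X^-$, and $X\le X^-+X^+$.
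\end{proof}

\begin{proposition}\label{prop:lln}
Let $\min(t,n-t)/W\to\infty$. For all $K_0,\eps>0$ there is $c'>0$ such that
\[
\PP\big(|N(I,I')-\nu(I,I')|>\eps W\big)\le e^{-c'W}
\]
for all intervals $I,I'\subset[t-K_0W,t+K_0W]$.
\end{proposition}

\begin{proof}
Let $\ell_i$ be the number of loops that visit site $i$, and put $q(y)=\max_i\PP(\ell_i>y)$. For the moment let $t\in[n]$ be arbitrary. The loops that avoid $[t-L,t+L]$ do not depend on the inner rings. There are at most $\ell_{t-L}+\ell_{t+L}+\cyc_V$ other loops. Since $\lambda\ge1$, conditioning on the outer rings gives, for every event $\mathcal B$ and every $y$,
\begin{equation}\label{eq:transfer}
\PP(\mathcal B)\le2q(y)+\lambda^{2y}\sup\EE_V\big[\lambda^{\cyc_V}\mathbf 1_{\mathcal B}\big].
\end{equation}
The supremum is over the outer rings.

Apply this to $\mathcal B=\{\ell_t>y\}$, with $2y$ in place of $y$. We have $\ell_t\le\cyc_V+X$. Take an integer $M\ge e\lambda^4$. Lemma \ref{lem:moments} and the Cauchy--Schwarz inequality give
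\[
q(y)\le2q(2y)+e^{-y}\sup\EE_VM^{2\cyc_V+X}\le2q(2y)+e^{-y+M^2\beta/L+o(W)}.
\]
Given $\delta>0$, choose $K$ so large that the last term is at most $e^{-y+\delta W}$. Since $q(y)=0$ for $y\ge n$, iteration yields
\[
q(2\delta W)\le e^{\delta W}\sum_{j\ge0}2^je^{-2^{j+1}\delta W}\le2e^{-\delta W}.
\]

Now let $\mathcal B$ depend only on the inner rings, for some fixed $K$. Use \eqref{eq:transfer} with $y=2\delta W$ and $\delta$ small, and apply Cauchy--Schwarz again. We find that if $\PP_1(\mathcal B)$ is exponentially small in $W$, then so is $\PP(\mathcal B)$.

Under $\PP_1$ each strand is a simple random walk run for time $\beta$. So $\EE_VN_V\ge\nu(I,I')-\eps W/2$ when $K$ is large. By the third bound of Lemma \ref{lem:moments}, the preceding paragraph applies to $\mathcal B=\{N_V<\nu(I,I')-\eps W\}$. This gives the lower bound on $N(I,I')$. The upper bound follows from the lower bounds for two long intervals adjacent to $I'$, because $N(I,[n])=|I|$.
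\end{proof}

\subsection{Exits from an initial segment}
Fix an interval $\mathcal R\subset[n]$ of length $O(\beta)$ whose distance from $\{1,n\}$, divided by $W$, tends to infinity. Every \emph{level} $t$ used below lies in $\mathcal R$, and its distance from the ends of $\mathcal R$, divided by $W$, also tends to infinity. Under \eqref{eq:hyp} we choose $\mathcal R$ so that all points of $[s_1,s_k]$ are levels.

Call a quantity \emph{negligible} if it is $O(W^{-A})$ for every $A$. By Proposition \ref{prop:lln}, a union bound and a diagonal argument, there is an event $\LL$ such that $\PP(\LL^c)$ is negligible and
\[
N(I,I')=\nu(I,I')+o(W)\quad\text{on }\LL
\]
for all intervals $I,I'\subset\mathcal R$ with $\operatorname{diam}(I\cup I')=O(W)$.

A \emph{diagram} $G$ is a digraph on a subset of $[n]$ consisting of disjoint cycles and a bounded number of paths. One-point paths are allowed. Write $G\subset\sigma$ if all its arcs are of the form $i\to\sigma(i)$, and let $\PP_G$ be $\PP$ conditioned on $G\subset\sigma$. An arc is \emph{new} if it is not in $G$.

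To \emph{reveal} a diagram means to read values of $\sigma$ or $\sigma^{-1}$ one at a time, each question and the decision to stop depending only on earlier answers. If the result is $G$, the conditional law is $\PP_G$.

We always assume that $\PP_G(\LL^c)$ is negligible. If further arcs are revealed, Markov's inequality shows that the new value of this probability is at most the square root of the old one, outside an event of negligible conditional probability. We discard such events, since all our error terms are far larger.

Say that $G$ is \emph{thin above $t$} if it has $o(W)$ vertices greater than $t$. For $x\le t+1$, the \emph{exit} of $x$ from $[t]$ is the first of $\sigma(x),\sigma^2(x),\dots$ that exceeds $t$, if there is one. It is \emph{new} if the arc leading to it is new. Backward exits are defined with $\sigma^{-1}$ and satisfy the same estimates.

\begin{lemma}\label{lem:exit}
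Let $G$ be thin above $t$, let $x\le t+1$, and fix $K\ge1$. Under $\PP_G$, the probability that $x$ has a new exit from $[t]$
\begin{enumerate}
\item[(a)] at a given point $w>t$ is at most $C/W$;
\item[(b)] at a given point $w>t+KW$ is at most $C/(KW)$;
\item[(c)] somewhere above $t+KW$ is at most $C/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma\in\LL$ contain $G$, and let $e\to w$ be the new exit arc. Note that $e\le t+1$.

(a) Choose two new arcs:
\begin{itemize}
\item $z^-\to z$ from $(t+1,t+W]$ to $(t-W,t]$, where $z$ is neither $x$ nor the beginning of a path of $G$;
\item $x'\to y'$ from $(t-2W,t-W]$ to $(t,t+W]$, where $x'\ne e$.
\end{itemize}
There are at least $cW^2$ choices. The point $z$ is not a vertex of $G$, and neither $z$ nor $x'$ lies on the orbit from $x$ to $e$.

Uncross $e\to w$ and $z^-\to z$. If $\sigma(z)\le t$, also uncross $x'\to y'$ and $z\to\sigma(z)$. The result $\sigma'$ contains $G$, and $\PP(\sigma)\le\lambda^2\PP(\sigma')$ by \eqref{eq:uncross}. In $\sigma'$ the orbit of $x$ runs to $e$, then to $z$, and then exits. So $\sigma'$ determines $e$, $z$ and $z^-=\sigma'^{-1}(w)$. To recover $\sigma$ we need only know $x'$ and whether the second uncrossing was made, which leaves $O(W)$ possibilities. Double counting proves (a).

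(b), (c) Choose a new arc $x'\to y'$ with both ends in $(t+1,t+KW]$ and $|x'-y'|\le W$. There are at least $cKW$ choices. Uncross it with $e\to w$. The exit arc of $x$ in $\sigma'$ is $e\to y'$. If $w$ is prescribed, then $x'=\sigma'^{-1}(w)$. Otherwise $x'$ has at most $2W+1$ possible values. Double counting proves both bounds.
\end{proof}

\begin{lemma}\label{lem:peak}
Let $G$ be thin above $t$. Consider pieces of orbit of positive length from $x$ to $y$, with $x=y$ allowed.
\begin{enumerate}
\item[(a)] Let $u>\max(x,y,t)$ be a level. The $\PP_G$-probability that such a piece has largest vertex $u$, with both arcs at $u$ new, is at most $C/W^2$.
\item[(b)] Let $x>t$ and $x+D\ge x$ be levels. The $\PP_G$-probability that such a piece consists of new arcs and stays in $[x+D]$ is at most $C/W+CD/W^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the point $u$ is both the exit of $x$ and the backward exit of $y$ from $[u-1]$. Reveal the first and then the second, applying Lemma \ref{lem:exit}(a) each time. For (b), sum (a) over $u$. If the largest vertex is $x$ or $y$, apply Lemma \ref{lem:exit}(a) or its backward version at the level just below that vertex.
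\end{proof}

Suppose that $x_1<x_2$ have no outgoing arcs in $G$. Uncrossing maps the event $\sigma(x_1)>y\ge\sigma(x_2)$ into the event $\sigma(x_2)>y\ge\sigma(x_1)$. Therefore
\begin{equation}\label{eq:crude}
\begin{aligned}
\PP_G(\sigma(x_1)>y)&\le\lambda\,\PP_G(\sigma(x_2)>y),\\
\PP_G(\sigma(x_2)\le y)&\le\lambda\,\PP_G(\sigma(x_1)\le y).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:steer}
For each $K\ge1$ there is $c_K>0$ with the following property. Let $G$ be thin above $t$, let $x$ have no outgoing arc in $G$, and let $|x-t|\le KW$. Then $\PP_G(\sigma(x)>t+KW)\ge c_K$. If $x>t$, then also $\PP_G(\sigma(x)\le t)\ge c_K$.
\end{lemma}

\begin{proof}
On $\LL$, the number of new arcs from $[x-W,x)$ to points above $t+KW$ is at least $W$ times a positive constant depending on $K$. Sum the first inequality of \eqref{eq:crude} over $x_1\in[x-W,x)$, with $x_2=x$. For the second claim, sum the other inequality over $x_2\in(x,x+W]$, with $x_1=x$.
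\end{proof}

\subsection{The weight of an arc}
The next lemma removes the factor $\lambda$ lost in uncrossing. Number the paths of $G$ from $1$ to $m$. For $\sigma\supset G$, let $\sigma_G\in\Sym_m$ send each path to the next path met by its orbit.

\begin{lemma}\label{lem:ewens}
Let $G$ be thin above $t$. Suppose that the paths $i\ne i'$ end at points $x,x'>t$, with $x,x'=t+O(W)$. Then for every $\pi\in\Sym_m$, with $\pi'=\pi\circ(i\,i')$,
\[
\lambda^{-\cyc\pi}\,\PP_G(\sigma_G=\pi)=\lambda^{-\cyc\pi'}\,\PP_G(\sigma_G=\pi')+o(1).
\]
In particular $\PP_G(x\sim x')=1/(\lambda+1)+o(1)$.
\end{lemma}

\begin{proof}
Fix $K$ and $r$. Choose an integer $D=o(W^2)$ with $D/W\to\infty$, growing so slowly that $t_j=t+jD$ is a level for $1\le j\le r$. Let $h_j,h_j'$ be the exits of $x,x'$ from $[t_j]$. Say that \emph{trial $j$ takes place} if both exits exist and are at most $t_j+KW$, and neither orbit has returned to a vertex of $G$ up to and including its exit. The trial \emph{succeeds} if moreover the strands from $h_j$ and $h_j'$ touch.

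Each orbit eventually returns to $G$, and it first does so at the beginning of a path. By Lemmas \ref{lem:peak}(b) and \ref{lem:exit}(a), the probability that this happens before or at the exit from $[t_r]$ is $o(1)$. By Lemma \ref{lem:exit}(c) and Markov's inequality, at least $r/2$ trials take place with probability $1-O(1/K)-o(1)$.

Reveal the two orbits level by level. When trial $j$ takes place, with $h_j<h_j'$ say, apply Lemma \ref{lem:steer} twice. With conditional probability at least $c_K^2$ we have $\sigma(h_j)>t_j\ge\sigma(h_j')$, and then the strands touch. So the probability that no trial succeeds is at most
\[
C/K+(1-c_K^2)^{r/2}+o(1).
\]
This is small if $K$ and then $r$ are large.

At the first successful trial, flip the coin at the first common ring of the two strands. The arcs of $G$ and all earlier strands of both orbits are unchanged. So this map is a $\PP_1$-preserving involution of the event that $G\subset\sigma$ and some trial succeeds. It replaces $\sigma_G$ by $\sigma_G\circ(i\,i')$ and preserves $\cyc\sigma-\cyc\sigma_G$. This proves the first claim.

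If $i$ and $i'$ lie in one cycle of $\pi$, then $\cyc\pi'=\cyc\pi+1$. Summing over these $\pi$ gives $\PP_G(x\not\sim x')=\lambda\PP_G(x\sim x')+o(1)$.
\end{proof}

Say that $G$ is \emph{sparse at $t$} if it is thin above $t-KW$ for every fixed $K$, and all its paths begin and end at $t+O(W)$. The following proposition is the counterpart of the rule behind \eqref{eq:J}.

\begin{proposition}\label{prop:arc}
Let $G$ be sparse at $t$, and let $x,y=t+O(W)$. Suppose that $x$ has no outgoing arc and $y$ no incoming arc in $G$. Put $\kappa=1$ if adding $x\to y$ to $G$ closes a cycle, and $\kappa=0$ otherwise. Then
\[
W\,\PP_G(\sigma(x)=y)=\lambda^\kappa\varphi\Big(\frac{y-x}W\Big)+o(1).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:exit}(a) or its backward version, any prescribed new arc with ends at $t+O(W)$ has conditional probability $O(1/W)$.

\emph{Step 1: uncrossing without loss.} Put $w(G)=\lambda^{-\cyc G}\PP(G\subset\sigma)$. Let $x_1<x_2$ have no outgoing arcs and $y_1<y_2$ no incoming arcs in $G$, all four points being $t+O(W)$. Let
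\[
G^\times=G\cup\{x_1\to y_2,\ x_2\to y_1\},\qquad G^\parallel=G\cup\{x_1\to y_1,\ x_2\to y_2\}.
\]
We claim that, up to a negligible multiple of $w(G)$,
\begin{equation}\label{eq:sharp}
w(G^\times)\le(1+o(1))\,w(G^\parallel).
\end{equation}
Sum \eqref{eq:uncross} over $\sigma\supset G^\times$. There are three cases.
\begin{itemize}
\item The points $x_1,x_2$ lie in one component of $G^\times$. The factor in \eqref{eq:uncross} is then $\lambda$, and $G^\parallel$ has one more cycle than $G^\times$.
\item They lie in different components, at least one of which is a cycle. The factor is $\lambda^{-1}$, and $G^\parallel$ has one cycle fewer.
\item They lie on different paths. The two diagrams have equally many cycles. By Lemma \ref{lem:ewens}, the mean of the factor is
\[
\lambda\cdot\frac1{\lambda+1}+\frac1\lambda\cdot\frac\lambda{\lambda+1}+o(1)=1+o(1).
\]
\end{itemize}
In each case \eqref{eq:sharp} follows.

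\emph{Step 2: convergence in distribution.} Average \eqref{eq:crude} over the points within distance $W$ on one side of $x$. All but $o(W)$ of them lie outside $G$. Using $\LL$, we see that $(\sigma(x)-x)/W$ is tight under $\PP_G$.

Next fix $y_0=t+O(W)$ and sum \eqref{eq:sharp} over $y_1\le y_0<y_2$ within distance $KW$ of $t$. A new cycle arises only if $y_1$ or $y_2$ takes one of boundedly many values, and such terms contribute $O(1/W)$ in conditional probability. Letting $K\to\infty$ and using tightness, we get
\[
\PP_G(\sigma(x_1)>y_0)\le\PP_G(\sigma(x_2)>y_0)+o(1).
\]
Average this over $x_2\in(x,x+\delta W]$ with $x_1=x$, and also over $x_1\in[x-\delta W,x)$ with $x_2=x$. By $\LL$, both averages equal $\int_{(y_0-x)/W}^\infty\varphi+O(\delta)+o(1)$. Hence $(\sigma(x)-x)/W$ is asymptotically standard normal.

The same holds for $(\sigma^{-1}(y)-y)/W$, even after $\sigma(x)$ has been revealed. So these two variables are asymptotically independent.

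\emph{Step 3: the local limit.} Write $f=\varphi((y-x)/W)$, $I=(x,x+\delta W]$ and $I'=(y,y+\delta W]$. Sum over distinct $x'\in I$ and $y'\in I'$ that are different from $x$, $y$ and the vertices of $G$. Step 2 gives
\[
\sum\frac{w(G\cup\{x\to y',\,x'\to y\})}{w(G)}=\delta^2(f+O(\delta))^2+o(1).
\]
On $\LL$ the interval $I$ contains $o(W)$ fixed points, as one sees by cutting it into short intervals. So the excluded pairs account for $o(W)$ arcs, and
\[
\sum\frac{w(G\cup\{x\to y,\,x'\to y'\})}{w(G)}=\lambda^{-\kappa}\,W\,\PP_G(\sigma(x)=y)\,\delta^2(f+O(\delta))+o(1).
\]
By \eqref{eq:sharp}, the first sum is at most the second plus $o(1)$. If we take $I'=[y-\delta W,y)$ instead, both formulas remain true and the inequality is reversed. Let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We need one fact on random walks. Let $Y_0=0,Y_1,\dots$ have independent standard normal increments, and for $y>0$ put
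\[
\omega(y)=\sum_{j\ge0}\EE\big[\varphi(y-Y_j);\ Y_0,\dots,Y_j\le y\big].
\]
This is the renewal density of the ascending ladder heights. These heights have a bounded decreasing density, and their mean is $1/\sqrt2$ by Spitzer's formula \cite[XVIII.5]{Fe71}. The renewal density theorem \cite[XI.3]{Fe71} gives
\begin{equation}\label{eq:renewal}
\omega(y)\to\sqrt2\qquad(y\to\infty).
\end{equation}

\begin{lemma}\label{lem:rate}
Let $t$ be a level whose distance from the tags, divided by $W$, tends to infinity. Let $a$ end a path and $b$ begin a path of a digraph $\gamma$. Let $\kappa\in\{0,1\}$ indicate whether $a\to b$ closes a cycle. Then
\[
\beta\,\PP\big(\Sigma_t=\gamma,\ \Sigma_{t+1}=\gamma\cup\{a\to b\}\big)=\lambda^\kappa\,\PP(\Sigma_t=\gamma)+o(1).
\]
\end{lemma}

\begin{proof}
Put $u=t+1$, and let $F$ be the event that there is a link $a\to b$ of height $u$. Fix a large $K$ and put $t'=t-\lceil KW\rceil$.

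By Lemma \ref{lem:peak}(a), the probability that some link has height in $(t',t]$ is $O(K/W)$. Once such a link is revealed, $F$ has conditional probability $O(W^{-2})$ by the same lemma. So it is enough to prove
\begin{equation}\label{eq:goal}
\beta\,\PP(\Sigma_{t'}=\gamma,\ F)=\lambda^\kappa\,\PP(\Sigma_{t'}=\gamma)+O(\eps_K)+o(1),
\end{equation}
where $\eps_K\to0$ as $K\to\infty$.

Reveal the forward and backward orbits of the tags in $[t']$ until they exit $[t']$ or close, exit arcs included. The resulting diagram $G$ determines $\Sigma_{t'}$. Call $G$ \emph{good} if it is sparse at $t$, no forward exit equals a backward exit, and all exits are at most $t-KW/2$.

Follow any one of these orbits on its own. By Lemma \ref{lem:steer}, each visit to $(t'-K'W,t']$ is followed at once by the exit with conditional probability at least $c_{K'}$. So the number of such visits is tight for every $K'$. Coinciding exits below $u$ produce a link of height in $(t',t]$. Together with Lemma \ref{lem:exit}(c), this shows that $G$ is good with probability $1-O(1/K)-o(1)$.

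We first bound the contribution of the other diagrams. The part of $F$ in which both arcs at $u$ are new has $\PP_G$-probability $O(W^{-2})$. In the remaining part, $u$ is already the exit of $s_a$ or the backward exit of $s_b$ from $[t']$. Reveal that orbit first and use Lemma \ref{lem:exit}(b), then use Lemma \ref{lem:exit}(a) for the other orbit at level $t$. This part has probability $O(K^{-1}W^{-2})$. Thus diagrams that are not good contribute $O(1/K)+o(1)$ to \eqref{eq:goal}.

Now let $G$ be good, with $\Sigma_{t'}=\gamma$. Let $t-yW$ be the exit of $s_a$ and $t-y'W$ the backward exit of $s_b$. We may assume that $y$ and $y'$ converge, to limits in $[K/2,K]$ which we denote by the same letters.

Continue the forward orbit for at most $M$ steps, stopping if it leaves $(t-K'W,t]$ or meets $G$. Proposition \ref{prop:arc} applies at each step. So $W$ times the probability of stopping at $u$ tends to the series for $\omega(y)$, restricted to $j<M$ and to walks that stay above $y-K'$. The probability of stopping inside $[t]$ is asymptotically as small as we please if $M$ and then $K'$ are large. In that case $F$ has conditional probability $O(W^{-2})$ by Lemma \ref{lem:peak}(a).

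If the orbit stops at $u$, the enlarged diagram is still sparse, and the path through $s_a$ now ends at $u$. Continue the backward orbit of $s_b$ in the same way, bounding the remainder by Lemma \ref{lem:exit}(a). The computation is unchanged, except that the last arc, which leaves $u$, carries the factor $\lambda^\kappa$ in Proposition \ref{prop:arc}. Letting $K'\to\infty$ and $M\to\infty$, we obtain
\[
W^2\,\PP_G(F)=\lambda^\kappa\omega(y)\omega(y')+o(1).
\]
Since $W^2=2\beta$, \eqref{eq:goal} follows from \eqref{eq:renewal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:exit}(a), the probability that some link has a tag as its height is $O(1/W)$. So, with probability tending to one, each tag enters $\Sigma_t$ as a one-point path.

If $t+1$ is not a tag, at most one link has height $t+1$, and this happens with probability $O(1/\beta)$ by Lemma \ref{lem:peak}(a). Let $\mu_t$ be the law of $\Sigma_t$, and let $Q$ be the generator of $\Sigma^*$ between appearances of vertices. Lemma \ref{lem:rate} gives
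\[
\mu_{t+1}=\mu_t(1+Q/\beta)+o(1/\beta)
\]
uniformly over levels at distance at least $W^{3/2}$ from the tags. The other steps contribute $o(1)$ in total. Iterating over $O(\beta)$ steps, we find that
\begin{equation}\label{eq:chain}
\Sigma_t\to\Sigma^*(x)\quad\text{in distribution}
\end{equation}
for every level $t\ge s_k$ with $(t-s_1)/\beta\to x$.

Take $t=s_k$, and reveal the forward and backward orbits of the tags up to their exits from $[t]$. With probability $1-O(1/K)-o(1)$, the exits are at most $t+KW$ and no forward exit equals a backward exit. Then the $m$ paths of the revealed diagram $G$ correspond to those of $\Sigma_t$. Applying Lemma \ref{lem:ewens} to every pair of paths gives
\begin{equation}\label{eq:ewens}
\PP_G(\sigma_G=\pi)=\frac{\lambda^{\cyc\pi}}{\lambda(\lambda+1)\cdots(\lambda+m-1)}+o(1).
\end{equation}
The chain $\Sigma^*$ completes $m$ paths with the same law. Indeed, each $\pi$ arises from $m!$ sequences of jumps, and each sequence has probability $\lambda^{\cyc\pi}/\prod_{j\le m}j(\lambda+j-1)$. Hence $\Sigma_n\to\Sigma^*(\infty)$.

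For $k=2$, the first path survives until time $x_2$ with probability $e^{-\lambda(x_2-x_1)}$. The two tags then end in one cycle with probability $1/(\lambda+1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:length}}
Let $g(x_0,\dots,x_m)$ be the probability that $\Sigma^*(\infty)$ is a single cycle when vertices appear at the times $x_0,\dots,x_m$, in any order. Then
\[
\int_{\mathbb R^m}g(0,x_1,\dots,x_m)\,dx=(m+1)!\,d_m,
\]
where $d_m$ is the integral of $g$ over the $m$ gaps between consecutive times.

In a history that ends in a single cycle, no cycle closes before the last jump. Until then the number of paths follows a Dyck path with $m$ rises and base height $1$. Integrating over the time spent at height $j$ gives the factor $1/(j(\lambda+j-1))$. The next step is a rise, of weight $1$, or a fall, of weight $j(j-1)$. The final closing has probability one. So a rise from height $j$ and its matching fall together have weight
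\[
\frac1{j(\lambda+j-1)}\cdot\frac{(j+1)j}{(j+1)(\lambda+j)}=\alpha_j.
\]
By Flajolet's theorem \cite{Fl80}, $\sum_md_mz^m$ is the fraction in \eqref{eq:S}. In particular $d_m\le4^m$.

Let $\mathcal C$ be the cycle through $s$, and put $\Lambda_K=\beta^{-1}|\mathcal C\cap[s-K\beta,s+K\beta]|$. These variables are bounded for fixed $K$. By Theorem \ref{thm:main} and dominated convergence,
\[
\EE\Lambda_K^m\to\int_{[-K,K]^m}g(0,x_1,\dots,x_m)\,dx.
\]
By \eqref{eq:chain} with one tag, and by reflection, $\PP(\Lambda_K\ne|\mathcal C|/\beta)\le2e^{-\lambda K}+o(1)$. So $|\mathcal C|/\beta$ is tight. Letting $K\to\infty$, we see that every limit law has Laplace transform $\sum_m(m+1)d_m(-z)^m$ for small $z\ge0$. This determines the law and proves \eqref{eq:S}.

In the second regime, $k$ uniformly chosen tags satisfy \eqref{eq:hyp} in probability, with all $x_a=0$. The induced permutation therefore tends to the Ewens law \eqref{eq:ewens} with $m=k$. By Kingman's correspondence \cite[Chapters 2 and 3]{Pi06}, convergence of all sampled partitions to the Ewens partitions is equivalent to convergence of the ranked frequencies to the Poisson--Dirichlet law. \qed

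\section{Interpretation using spin operators}

We now prove Theorem \ref{thm:spin}. Let $\lambda=2$. The exchange of two tensor factors is $\frac12+2\mathbf S_x\cdot\mathbf S_y$. So $e^{-\mathcal H/T}$ is proportional to $e^{-\beta H}=\sum_\sigma p_\beta(\sigma)\sigma$, where $H=\sum_x(1-(x\ x+1))$.

\begin{proof}[Proof of (a)]
Place $2\times2$ matrices $A_1,\dots,A_k$ at the tags. For a path or cycle $P$ on a subset of $[k]$, let $A_P$ be the product of the matrices along $P$, written from right to left. For a unit vector $\mathbf b$ put $f_A(\mathbf b)=\tr A(\frac12+\mathbf b\cdot\mathbf S)$, and define
\[
\Phi(\gamma,\mathbf b)=\prod_{P\text{ cycle of }\gamma}\tfrac12\tr A_P\prod_{P\text{ path of }\gamma}f_{A_P}(\mathbf b).
\]
If $\gamma$ is a permutation, this does not depend on $\mathbf b$. The trace of a permutation times a tensor product of matrices factors over the cycles. Hence
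\[
\langle A_1\cdots A_k\rangle=\EE\,\Phi(\Sigma_n)\to\EE\,\Phi(\Sigma^*(\infty)).
\]

Checking on the basis $1,S^1,S^2,S^3$, we find that on the sphere
\[
\Delta f_A=2\big(\tfrac12\tr A-f_A\big),\qquad 2\nabla f_A\cdot\nabla f_B=f_{AB}+f_{BA}-2f_Af_B.
\]
The first identity corresponds to closing a path at rate $2$. The second corresponds to joining two paths, in either order, at rate $1$. Thus $\Delta\Phi=Q\Phi$, with $Q$ acting on $\gamma$, and so $e^{x\Delta}\Phi=e^{xQ}\Phi$. The appearance of vertex $a$ multiplies $\Phi$ by $f_{A_a}$. Since $\mathbf b$ is reversible, induction on $k$ gives, for $x\ge x_k$,
\[
\EE\Big[\prod_af_{A_a}(\mathbf b(x_a))\,\Big|\,\mathbf b(x)=\mathbf b_0\Big]=\EE\,\Phi(\Sigma^*(x),\mathbf b_0).
\]
Integrate over $\mathbf b_0$ and let $x\to\infty$. Since $f_{S^i}=b^i/2$, this proves the convergence. The two-point formula follows from \eqref{eq:toth} and Theorem \ref{thm:main}.
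\end{proof}

\begin{proof}[Proof of (b)]
We first derive a uniform bound by the method of \cite{MS77,KT92}. Let $x<y$, $\beta\ge1$ and $S^\pm=S^1\pm iS^2$. Let $a_j$ increase with slope $1/\beta$ on $[x,y]$ and be constant on either side. Conjugation by $\exp(\sum_ja_jS^3_j)$ multiplies $S^+_xS^-_y$ by $e^{-(y-x)/\beta}$. It turns $H$ into an operator whose Hermitian part differs from $H$ by at most $(y-x)(\cosh\beta^{-1}-1)$ in norm. The trace norm of $e^B$ is at most $\tr e^{(B+B^*)/2}$, by the Trotter formula and H\"older's inequality. Therefore
\[
\tfrac12\PP(x\sim y)=\langle S_x^+S_y^-\rangle\le e^{-(y-x)(\beta^{-1}-\beta(\cosh\beta^{-1}-1))}\le e^{-(y-x)/(3\beta)}.
\]
Since $n/\beta\to\infty$, Theorem \ref{thm:main} and dominated convergence now give
\[
\frac{4T\chi_n}\beta=\frac1{n\beta}\sum_{x,y}\PP(x\sim y)\to\int_{\mathbb R}\tfrac13e^{-2|r|}\,dr=\frac13.
\]
As $\beta=J/(2T)$, this says that $T^2\chi_n\to J/24$.
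\end{proof}

\begin{proof}[Proof of (c)]
The operator $2\beta^{-1}\sum_xS^3_x$ is bounded uniformly in $\beta$. By (a) and dominated convergence, its moments tend to those of $\int_0^\tau b^3(x)\,dx$; terms with repeated sites contribute $O(1/\beta)$. So the limit $\Psi(\tau,h)$ exists. By the Feynman--Kac formula it is the mean over the sphere of $e^{\tau(\Delta+hb^3)}1$. Its Laplace transform is the mean of $(z-\Delta-hb^3)^{-1}1$.

In the orthonormal basis of Legendre polynomials in $b^3$, the operator $-\Delta$ is diagonal with entries $j(j+1)$. Multiplication by $b^3$ is tridiagonal, with zero diagonal and off-diagonal entries $j/\sqrt{4j^2-1}$. For $z>|h|$, expand the resolvent in powers of $h$. The result is a convergent sum over weighted Dyck paths, and \cite{Fl80} gives \eqref{eq:rotor}.
\end{proof}

\section{Concluding remarks}

Our limits are taken at distances of order $\beta$, and two exchanges of limits remain open. First, we have not identified the exact rate of decay of $\langle\mathbf S_x\cdot\mathbf S_y\rangle$ when $|x-y|\to\infty$ before $T\to0$. Second, Theorem \ref{thm:spin}(c) treats a magnetic field only for $n=O(\beta)$. The magnetization curve predicted in \cite{NT94,TNS96} for the infinite chain amounts to the following statement.

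\begin{conjecture}
For $h\in\mathbb R$, the limit
\[
\lim_{\beta\to\infty}\lim_{n\to\infty}\frac\beta n\log\Big\langle\exp\Big(\frac{2h}\beta\sum_xS^3_x\Big)\Big\rangle
\]
is the largest pole in $z$ of the fraction \eqref{eq:rotor}.
\end{conjecture}

We used $\lambda\ge1$ in an essential way only in \eqref{eq:transfer}, and we expect Theorem \ref{thm:main} to hold for all $\lambda>0$. For chains of higher spin, two strands can pass each other without touching, so a substitute for \eqref{eq:uncross} would be needed.

\begin{thebibliography}{99}
\bibitem{Fe71} W. Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed., Wiley, 1971.
\bibitem{Fl80} P. Flajolet, Combinatorial aspects of continued fractions, \emph{Discrete Math.} 32 (1980), 125--161.
\bibitem{GP18} A. Gladkich and R. Peled, On the cycle structure of Mallows permutations, \emph{Ann. Probab.} 46 (2018), 1114--1169.
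\bibitem{HMZ21} B. Han, J. Mao and J. Zeng, Equidistributions around special kinds of descents and excedances, arXiv preprint, 2021.
\bibitem{KT92} T. Koma and H. Tasaki, Decay of superconducting and magnetic correlations in one- and two-dimensional Hubbard models, \emph{Phys. Rev. Lett.} 68 (1992), 3248--3251.
\bibitem{Li85} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.
\bibitem{LW23} R. Lyons and G. White, Monotonicity for continuous-time random walks, \emph{Ann. Probab.} 51 (2023).
\bibitem{MS77} O. A. McBryan and T. Spencer, On the decay of correlations in $SO(n)$-symmetric ferromagnets, \emph{Comm. Math. Phys.} 53 (1977), 299--302.
\bibitem{NT94} H. Nakamura and M. Takahashi, Universal scaling function of the ferromagnetic Heisenberg chain, \emph{J. Phys. Soc. Japan} 63 (1994).
\bibitem{NS21} M. Napi\'orkowski and R. Seiringer, Free energy asymptotics of the quantum Heisenberg spin chain, \emph{Lett. Math. Phys.} 111 (2021).
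\bibitem{Pi06} J. Pitman, \emph{Combinatorial Stochastic Processes}, Lecture Notes in Math. 1875, Springer, 2006.
\bibitem{SZ20} A. D. Sokal and J. Zeng, Some multivariate master polynomials for permutations, set partitions, and perfect matchings, and their continued fractions, \emph{Adv. in Appl. Math.} 138 (2022), 102341.
\bibitem{Ta86} M. Takahashi, Quantum Heisenberg ferromagnets in one and two dimensions at low temperature, \emph{Prog. Theor. Phys. Suppl.} 87 (1986), 233--246.
\bibitem{TNS96} M. Takahashi, H. Nakamura and S. Sachdev, Universal low-temperature properties of quantum and classical ferromagnetic chains, \emph{Phys. Rev. B} 54 (1996), R744.
\bibitem{TY85} M. Takahashi and M. Yamada, Spin-1/2 one-dimensional Heisenberg ferromagnet at low temperature, \emph{J. Phys. Soc. Japan} 54 (1985), 2808--2811.
\bibitem{To93} B. T\'oth, Improved lower bound on the thermodynamic pressure of the spin 1/2 Heisenberg ferromagnet, \emph{Lett. Math. Phys.} 28 (1993), 75--84.
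\bibitem{Zh23} C. Zhong, Cycle structure of Mallows permutation model with the $L^1$ distance, arXiv:2312.15833.
\end{thebibliography}

\end{document}
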